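\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\col}{\mathrm{Col}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\h}{\mathrm{ht}}
\newcommand{\res}{\upharpoonright}
\newcommand{\ka}{\kappa}
\newcommand{\kp}{\kappa^+}
\newcommand{\la}{\lambda}
\newcommand{\GCH}{\textsf{GCH}}

\begin{document}

\title[Club Isomorphisms and GCH]{Club Isomorphisms of Higher Aronszajn Trees and the Generalized Continuum Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}


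\begin{abstract}
Assuming a totally indescribable cardinal, we prove that \GCH\ is consistent with the statement that any two normal countably closed $\omega_2$-Aronszajn trees are club isomorphic. The same is true of $\ka$-complete $\kp$-Aronszajn trees for any given regular uncountable $\ka$. The analogous statement on $\omega_1$ is false by a theorem of Abraham-Shelah.
\end{abstract}

\maketitle

A \emph{club isomorphism} between two trees of the same height is an isomorphism between their restrictions to some club of levels. For $\omega_1$-Aronszajn trees the basic theory is due to Abraham-Shelah \cite{AS}, and it has two sides. Under \textsf{PFA} there is just one normal $\omega_1$-Aronszajn tree up to club isomorphism. If $2^\omega < 2^{\omega_1}$, then by way of the weak diamond principle there are $2^{\omega_1}$ many.

Both sides have been studied at $\kp$, where $\ka$ is uncountable and $\ka^{<\ka} = \ka$. Here one considers $\ka$-complete trees, since otherwise the closure of the levels already distinguishes between trees. Krueger \cite{K1} used an ineffable cardinal to make all normal countably closed $\omega_2$-Aronszajn trees club isomorphic. His forcing is a countable support iteration in the style of Laver-Shelah \cite{LS}, and \GCH\ fails in the resulting model. On the other side, Chavez-Krueger \cite{CK} obtained $2^{(\kp)}$ many pairwise far $\kp$-Aronszajn trees from $\Diamond(\kp \cap \cof(\ka))$, and Krueger \cite{K2} obtained such a family from an instance of the proxy principle of Brodsky-Rinot \cite{BR}. These results leave open whether the second Abraham-Shelah theorem itself generalizes. Does \GCH\ alone imply that there are two normal $\ka$-complete $\kp$-Aronszajn trees which are not club isomorphic?

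We show that it does not. If \GCH\ holds, $\ka$ is regular and uncountable, and $\la > \ka$ is totally indescribable, then there is a $\ka$-closed forcing extension in which $\la = \kp$, \GCH\ holds, and any two normal $\ka$-complete $\kp$-Aronszajn trees are club isomorphic (Theorem \ref{main}). So the guessing hypotheses in \cite{CK} and \cite{K2} cannot be dropped, even if we ask for only two trees. The theorem also lowers the large cardinal needed for the main result of \cite{K1}, since an ineffable cardinal is a limit of totally indescribable cardinals.

In our model all $\kp$-Aronszajn trees are special, so there are no $\kp$-Suslin trees. The consistency of this weaker conclusion with \GCH, a problem going back to the 1970s, is the subject of a preprint of Asper\'o-Golshani \cite{AG}, who propose a Laver-Shelah iteration with side conditions. Our argument is independent of theirs.

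We force with a L\'evy collapse followed by an iteration, with supports of size $\ka$, which adds club isomorphisms by initial segments and adds no subsets of $\ka$. Several ingredients are borrowed. Promises come from the work of Jensen and Shelah on specializing trees without adding reals (see \cite[Chapter V]{PIF}), and the splitting of new branches comes from \cite{LS}. Iterations of the same general shape were used by Shelah to force uniformization at $\omega_2$ with \GCH\ (see \cite{SK}), and diamond on $\ka$ is a familiar aid in fusion arguments (see \cite{Ka}). The main difficulty occurs at limit stages of small cofinality. At a level of cofinality $\ka$, infinitely many of the generic isomorphisms have to respect a single choice of branches, although each of them is added before the later trees are known. We deal with this by means of promises which use a diamond sequence on $\ka$ to make all of the coordinates respect the same choice.

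In Section 1 we define the forcing for one pair of trees. In Section 2 we describe its iterations, together with a procedure, called a play, for building a filter on an iteration one coordinate at a time. In Section 3 we prove that plays produce generic filters. In Section 4 we use plays to construct master conditions and prove the main theorem.

\section{Aronszajn trees and promises}

In Sections 1--3 we assume that \GCH\ holds, $\ka$ is a regular uncountable cardinal, and $\la = \kp$. A set or sequence is \emph{small} if it has size less than $\ka$. A forcing is \emph{$\ka$-closed} if small descending sequences have lower bounds, and \emph{$\la$-distributive} if the intersection of $\ka$ many dense open sets is dense.

Our notation for trees follows \cite{K2}. So $T(\alpha)$ is level $\alpha$ of $T$, and $T \res c$ is the set of nodes with height in $c$. A $\la$-tree is \emph{normal} if it has a unique root, nodes of limit height are determined by their predecessors, and every node has two incomparable extensions and has extensions on all higher levels. It is \emph{$\ka$-complete} if every small chain has an upper bound.

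Call $T$ \emph{standard} if it is a normal $\ka$-complete $\la$-Aronszajn tree which is a downwards closed subset of ${}^{<\la}\ka$ ordered by inclusion. Every normal $\ka$-complete $\la$-Aronszajn tree is isomorphic to a standard one, and there is a special standard tree \cite[Section 1]{K2}. In a standard tree, every node has $\ka$ many extensions on all sufficiently high levels. A \emph{cofinal branch} of $T$, in an outer model, is a function $b : \la \to \ka$ whose proper initial segments are in $T$.

A \emph{matching} is a small injective partial function. Let $s$ be a matching between sets of sequences of length at least $\alpha$. We write $s \res \alpha$ for $\{ (a \res \alpha, b \res \alpha) : (a,b) \in s \}$. We say that $s$ is \emph{separated at $\alpha$} if restriction to $\alpha$ is injective on $\dom(s)$ and on $\ran(s)$. In that case $s \res \alpha$ is a matching. We say that $s$ \emph{avoids} a set $Z$ if no member of $\dom(s) \cup \ran(s)$ equals or extends a member of $Z$.

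Fix standard trees $T$ and $U$. An \emph{approximation} is a pair $(c,f)$ such that $c \subseteq \la$ is closed, $0 \in c$, every member of $c$ other than $0$ and the limit points of $c$ has cofinality $\ka$, and $f : T \res c \to U \res c$ is an isomorphism. A matching $s$ of nodes or branches of $T$ with those of $U$ \emph{agrees with $f$ at $\beta \in c$} if $s \res \beta \subseteq f$. Agreement at $\beta$ implies agreement at the smaller members of $c$. If $\beta$ is a limit point of $c$, then the converse holds as well.

For each $\delta \in \la \cap \cof(\ka)$, let $\langle \delta[i] : i < \ka \rangle$ be increasing, continuous, and cofinal in $\delta$. We also fix enumerations of $T(\delta)$ and $U(\delta)$ of length $\ka$. These choices will matter only modulo a club subset of $\ka$.

\begin{definition}
A \emph{guessing system} consists of an injection $\cd : H(\la) \to {}^\ka 2$ and, for each $\delta \in \la \cap \cof(\ka)$, a set $S_\delta \subseteq \ka$ and a sequence $\langle (u_{\delta,i}, h_{\delta,i}) : i \in S_\delta \rangle$, where $u_{\delta,i} : i \to \delta$ and $h_{\delta,i}$ is a partial function from ${}^i 2$ to ${}^i 2$. We require that whenever $u : \ka \to \delta$, and $a_\nu, b_\nu \in {}^\ka 2$ for $\nu < \ka$ with the $a_\nu$ distinct, there are stationarily many $i \in S_\delta$ such that $u_{\delta,i} = u \res i$ and $h_{\delta,i}(a_\nu \res i) = b_\nu \res i$ for all $\nu < i$.
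\end{definition}

By routine coding, such a sequence can be obtained from $\Diamond(S_\delta)$. The usual proof that $\ka$-closed forcing preserves diamond sequences shows that the guessing property persists in $\ka$-closed extensions. We assume from now on that a guessing system is given.

\begin{definition}
A \emph{promise} for $T$ and $U$ is a triple $\Gamma = (C, \mathcal F, \Sigma)$ such that:
\begin{enumerate}
\item $C \subseteq \la$ is a club;
\item for each $\gamma < \la$, $\mathcal F(\gamma)$ is a family of at most $\ka$ many sets of matchings between $T(\gamma)$ and $U(\gamma)$;
\item for each $\delta \in \la \cap \cof(\ka)$ and $i < \ka$, $\Sigma(\delta,i)$ is a matching between $T(\delta)$ and $U(\delta)$.
\end{enumerate}
Let $\Gamma \res \delta := (C \cap \delta, \mathcal F \res \delta, \Sigma \res (\delta \times \ka))$, which is a member of $H(\la)$.
\end{definition}

Fix a set $A \subseteq \la$, which will serve as a label for a coordinate of the iteration. We say that $i$ is \emph{reserved for $\Gamma$ at $\delta$} if $i \in S_\delta$ and
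$$
h_{\delta,i}(\cd(A \cap \delta) \res i) = \cd(\Gamma \res \delta) \res i.
$$
If $\Gamma \res \delta \ne \Gamma' \res \delta$, then only boundedly many $i < \ka$ are reserved at $\delta$ for both $\Gamma$ and $\Gamma'$.

\begin{definition}
An approximation $(c,f)$ \emph{obeys $\Gamma$ above $\beta \in c$} if the following hold for every $\gamma \in c$ greater than $\beta$.
\begin{itemize}
\item[(O1)] $\gamma \in C$.
\item[(O2)] Suppose that $\gamma$ is the successor in $c$ of $\gamma'$ and $F \in \mathcal F(\gamma)$. If all members of $F$ agree with $f$ at $\gamma'$, and every small subset of $T(\gamma) \cup U(\gamma)$ is avoided by some member of $F$, then some member of $F$ is a subset of $f$.
\item[(O3)] Suppose that $\gamma$ is a limit point of $c$ of cofinality $\ka$. Then for club many $i < \ka$: if $i$ is reserved for $\Gamma$ at $\gamma$, and $\Sigma(\gamma,i)$ agrees with $f$ at every member of $c \cap \gamma[i]$ and avoids the first $i$ nodes of $T(\gamma)$ and of $U(\gamma)$, then $\Sigma(\gamma,i) \subseteq f$.
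\end{itemize}
\end{definition}

\begin{definition}
Let $\q(T,U,A)$ be the set of triples $q = (c,f,\Psi)$, where $(c,f)$ is an approximation with $c$ bounded, and $\Psi$ is a set of at most $\ka$ many pairs $(\beta,\Gamma)$ such that $(c,f)$ obeys $\Gamma$ above $\beta$. Let $(c',f',\Psi') \le (c,f,\Psi)$ if $c'$ end-extends $c$, $f \subseteq f'$, and $\Psi \subseteq \Psi'$.
\end{definition}

We call $(c,f)$ the \emph{working part} of $q$ and $\max(c)$ its \emph{height}. A matching \emph{agrees with $q$} if it agrees with $f$ at $\max(c)$.

\begin{lemma} \label{basic}
\begin{enumerate}
\item Every small descending sequence in $\q(T,U,A)$ has a greatest lower bound, whose working part depends only on the working parts of the terms.
\item Every condition has extensions of arbitrarily large height.
\item Two conditions with the same working part have a common extension with that working part. If $(c,f,\Psi)$ is a condition, then so is $(c,f,\Psi \cup \{ (\max(c),\Gamma) \})$ for any promise $\Gamma$.
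\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take unions. If the heights have no maximum, add their supremum $\gamma$ to $c$. Since $\gamma$ has cofinality less than $\ka$ and the trees are standard, $f$ extends uniquely to level $\gamma$. The only requirement at $\gamma$ is (O1), which holds because clubs are closed.

(2) Let $(c,f,\Psi)$ have height $\beta$. Choose a large $\gamma$ of cofinality $\ka$ which is in all of the clubs appearing in $\Psi$, such that every node of height $\beta$ in either tree has $\ka$ many extensions on level $\gamma$. At most $\ka$ many sets $F$ coming from $\Psi$ satisfy the hypothesis of (O2) with $\gamma' = \beta$. In $\ka$ steps build an increasing sequence of matchings between $T(\gamma)$ and $U(\gamma)$ which agree with $f$ at $\beta$. At each step either put one more node into the domain or range, or add a member of one of the sets $F$ which avoids the nodes used so far. Add $\gamma$ to $c$ and add the resulting bijection to $f$.

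(3) is immediate.
\end{proof}

In particular, $\q(T,U,A)$ is $\la^+$-c.c. A generic filter gives an approximation $(c,f)$ with $c$ unbounded, which obeys $\Gamma$ above $\beta$ whenever $(\beta,\Gamma)$ appears in a member of the filter.

\section{Iterations and plays}

\begin{definition} \label{iteration}
An \emph{admissible iteration} of length $\xi \le \la^+$ is an iteration $\langle \p_\eta, \dot \q_\zeta : \eta \le \xi, \ \zeta < \xi \rangle$ with supports of size at most $\ka$ such that for all $\zeta < \xi$, $\p_\zeta$ is $\la$-distributive and forces that $\dot \q_\zeta = \q(\dot T_\zeta, \dot U_\zeta, A_\zeta)$. Here $\dot T_\zeta$ and $\dot U_\zeta$ are names for standard trees, and the $A_\zeta$ are distinct subsets of $\la$ in the ground model.
\end{definition}

Note that we do not assume that $\p_\xi$ itself is $\la$-distributive. By Lemma \ref{basic}(1), small descending sequences in $\p_\xi$ have greatest lower bounds, computed coordinatewise. If the sequence is contained in a generic filter, then so is this bound.

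A condition $p$ is \emph{determined at $\zeta$} if $p \res \zeta$ decides the working part of $p(\zeta)$, and is \emph{determined} if this holds for all $\zeta$. Again by Lemma \ref{basic}(1), the greatest lower bound $p$ of a small descending sequence $\langle p_\nu \rangle$ is determined at $\zeta$, provided that $p \res \zeta$ decides the working part of $p_\nu(\zeta)$ for cofinally many $\nu$.

\begin{lemma} \label{determined}
Let $\p_\xi$ be an admissible iteration.
\begin{enumerate}
\item For any small $d \subseteq \xi$, densely many conditions are determined at all $\zeta \in d$. If $\p_\xi$ is $\la$-distributive, then densely many conditions are determined.
\item Two determined conditions with the same working parts have a common extension with those working parts.
\item If densely many conditions are determined, then $\p_\xi$ is $\la^+$-c.c.
\end{enumerate}
\end{lemma}

\begin{proof}
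For (1), note that working parts belong to the ground model. Build a descending $\omega$-sequence in which each term decides the relevant working parts of the previous one. For (2), apply Lemma \ref{basic}(3) at each coordinate. Since there are $\la$ many working parts and $\la^\ka = \la$, (3) follows by a $\Delta$-system argument.
\end{proof}

So $\p_\zeta$ is $\la^+$-c.c.\ for all $\zeta < \xi$. Using nice names, we may therefore assume that $\p_\xi \subseteq H(\la^{++})$ has size at most $\la^+$.

For the rest of this section and the next, fix an admissible iteration of length $\xi < \la^+$ and an enumeration $\langle \pi_\alpha : \alpha < \la^+ \rangle$ of $\p_\xi$. Let $\Lambda > \la^+$ and $\B := \col(\ka,[\la,\Lambda))$. Thus a condition in $\B$ is a small partial function $k$ on $[\la,\Lambda) \times \ka$ with $k(\ell,i) < \ell$. We refer to $\ell$ as a \emph{location} and to $i$ as a \emph{time}. Let $K$ denote the generic function, and let $\B_\ell$ and $K \res \ell$ be the restrictions to locations less than $\ell$. For $\ell \ge \la^+$, the \emph{proposal at $(\ell,i)$} is $\pi_{K(\ell,i)}$ if $K(\ell,i) < \la^+$, and is the trivial condition otherwise. Finally, let $\R = \B * \dot{\mathbb D}$, where $\dot{\mathbb D}$ is any name for a $\ka$-closed forcing.

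The next definition abstracts the way in which master conditions will be built in Section 4. At coordinate $\zeta$ we will have to produce, in $\ka$ steps, a filter whose isomorphism extends to one more level of the trees, and that level is revealed only after the earlier coordinates are finished. The matchings $\sigma_{\zeta,i}$ below record our commitments on that level. The conditions of the filter are proposed by $K$, and a proposal is rejected if it violates a commitment.

\begin{definition} \label{play}
In a generic extension by $\R$, a \emph{play} of length $\xi$ consists of a condition $r_0 \in \p_\xi$ and a sequence of \emph{moves} $\langle (a_\zeta, \ell_\zeta, \tau_\zeta) : \zeta < \xi \rangle$ satisfying (P1)--(P4) below for all $\zeta < \xi$.
\begin{itemize}
\item[(P1)] The $a_\zeta$ are distinct ordinals less than $\ka$, $\tau_\zeta$ is a function, and $\sup(\{ \la^+ \} \cup \{ \ell_{\zeta'} : \zeta' < \zeta \}) < \ell_\zeta < \Lambda$.
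\item[(P2)] The sequence of moves up to and including move $\zeta$ is in $V[K \res \ell_\zeta]$.
\end{itemize}
For $i < \ka$, let $w_i := \{ \zeta < \xi : a_\zeta < i \}$ and
$$
\ell(\zeta,i) := \sup(\{ \la^+ \} \cup \{ \ell_{\zeta'} : \zeta' \in w_i, \ \zeta' \le \zeta \}).
$$
We define a descending sequence $\langle r_i : i < \ka \rangle$ in $\p_\xi$ by recursion on the coordinates. For $\eta \le \xi$, let $H_\eta$ be the filter on $\p_\eta$ generated by $\{ r_i \res \eta : i < \ka \}$.
\begin{itemize}
\item[(P3)] $H_\zeta$ is $V$-generic for $\p_\zeta$.
\end{itemize}
Given $H_\zeta$, define $r_i(\zeta)$ by recursion on $i$. At a limit $i$, it is the canonical name for the greatest lower bound of the earlier terms. Given $r_i(\zeta)$, let
$$
q_{\zeta,i} := r_i(\zeta)^{H_\zeta}, \qquad \sigma_{\zeta,i} := \tau_\zeta(\langle r_{i'}(\zeta) : i' \le i \rangle).
$$
\begin{itemize}
\item[(P4)] $\sigma_{\zeta,i}$ is a matching between cofinal branches of $\dot T_\zeta^{H_\zeta}$ and of $\dot U_\zeta^{H_\zeta}$ which agrees with $q_{\zeta,i}$ and includes $\bigcup_{i' < i} \sigma_{\zeta,i'}$. It equals this union if $K(\la,i) = 0$, and it is empty if $\zeta \notin w_i$.
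\end{itemize}
Let $\dot q$ be coordinate $\zeta$ of the proposal at $(\ell(\zeta,i),i)$. If $\sigma_{\zeta,i}$ does not agree with $\dot q^{H_\zeta}$, then the proposal is \emph{rejected} and $r_{i+1}(\zeta) := r_i(\zeta)$. Otherwise $r_{i+1}(\zeta)$ is the canonical name for the condition which is $\dot q$ if $\dot q \le r_i(\zeta)$, and is $r_i(\zeta)$ if not.
\end{definition}

Canonical names are chosen by fixed functions in $V$ which return the trivial name on trivial inputs. Each $w_i$ is small, and rejections before time $i$ occur only on $w_i$. So for any $\eta \le \xi$, the sequence $\langle r_{i'} \res \eta : i' \le i \rangle$ is computed in $V$ from a small amount of data, namely, a small set of proposals, the coordinates which use them, and the rejections. Since $\R$ is $\ka$-closed, this sequence is in $V$, and its terms are conditions.

Fix an $\R$-name for a play. For $x = (k,\dot v)$ and $y = (k',\dot v')$ in $\R$, write $y \le^\ell x$ if $\dot v' = \dot v$, $k \subseteq k'$, and $k' \setminus k$ involves only locations less than $\ell$.

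We say that $x$ \emph{fixes $\zeta$} if it decides $\ell_\zeta$ and, for some $\B_{\ell_\zeta}$-name, forces that the sequence in (P2) is the value of that name. In this case we write $y \le_\zeta x$ for $y \le^{\ell_\zeta} x$. We say that $x$ \emph{fixes $(\zeta,i)$} if in addition it decides $\langle r_{i'}(\zeta) : i' \le i \rangle$. If $x$ fixes $\zeta$, then below $x$ the whole play on the coordinates less than $\zeta$ is computed from $K \res \ell_\zeta$. If $x$ fixes $(\zeta,i)$, then so is $\sigma_{\zeta,i}$. Any statement about these objects can therefore be decided by passing to a $\le_\zeta$-extension. For example, we can decide in this way the value of $\sigma_{\zeta,i} \res \gamma$ for $\gamma < \la$, which is in $V$ by closure and distributivity.

\begin{definition}
Let $\eta \le \xi$. A condition $x = (k,\dot v)$ is \emph{ready below $\eta$} if for some limit ordinal $i < \ka$:
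\begin{itemize}
\item[(R1)] $x$ decides $w_i \cap \eta$ and $\langle r_{i'} \res \eta : i' \le i \rangle$;
\item[(R2)] for every $\zeta$ in $w_i \cap \eta$, $x$ fixes $\zeta$ and $r_i \res \eta$ is determined at $\zeta$;
\item[(R3)] $k(\la,i) = 0$, and every other $(\ell,i') \in \dom(k)$ has $i' < i$.
\end{itemize}
We call $i$ the \emph{time} of $x$, denoted by $i^x$, and write $w^x \cap \eta$ and $r^x \res \eta$ for the decided values of $w_i \cap \eta$ and $r_i \res \eta$. For $\zeta \in w^x \cap \eta$, let $\beta_\zeta(x)$ be the height of $r^x(\zeta)$. Let $\h_\eta(x)$ be the least of these heights, or $\la$ if there are none.
\end{definition}

A \emph{descent} is a descending sequence of conditions of $\R$ which have the same second coordinate and each of which satisfies (R3) for some $i$. The \emph{limit} of a small descent is obtained by taking the union $k$ of the first coordinates and setting $k(\la,i) = 0$, where $i$ is the supremum of the times. If there is a last term, then it is the limit.

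Suppose that $\langle x_\nu \rangle$ is a small descent, $\langle \eta_\nu \rangle$ is non-decreasing with supremum $\eta$, and $x_\nu$ is ready below $\eta_\nu$. The sequences $\langle w_i \rangle$ and $\langle r_i \rangle$ are continuous, so the limit $x$ is ready below $\eta$. The set $w^x \cap \eta$ is the union of the sets $w^{x_\nu} \cap \eta_\nu$, and $r^x \res \eta$ is the greatest lower bound of the conditions $r^{x_\nu} \res \eta_\nu$. If $\h_{\eta_\nu}(x_\nu) \ge \gamma$ for all large $\nu$, then $\h_\eta(x) \ge \gamma$.

\begin{lemma} \label{ready}
\begin{enumerate}
\item Every condition has an extension which is ready below $\xi$.
\item Suppose that $x$ fixes $\eta < \xi$ and forces that $p \in H_\eta$, and $\gamma < \la$. Then there is $y \le_\eta x$ which is ready below $\eta$ such that $r^y \res \eta$ is a determined extension of $p$ and $\h_\eta(y) \ge \gamma$.
\end{enumerate}
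\end{lemma}

\begin{proof}
Let $\eta := \xi$ in the case of (1). We build a descending $\omega$-sequence of conditions and an increasing sequence $\langle i_n \rangle$. Given $i_n$, extend the current condition to decide $w_{i_n} \cap \eta$ and $\langle r_{i'} \res \eta : i' \le i_n \rangle$ and to fix every $\zeta \in w_{i_n} \cap \eta$. Using (P3), extend it further to find $i_{n+1}$ for which it forces that $r_{i_{n+1}} \res \zeta$ decides the working part of $r_{i_n}(\zeta)$ for all such $\zeta$. We may take $i_{n+1}$ larger than all times used so far.

In the case of (2), $H_\eta$ is generic and $\p_\eta$ is $\la$-distributive. So we can also arrange that $r_{i_{n+1}} \res \eta$ extends $p$, decides all working parts of $r_{i_n} \res \eta$, and is forced to have height at least $\gamma$ on $w_{i_n} \cap \eta$. In this case all extensions can be taken to be $\le_\eta$-extensions.

Finally, take the union $k$ of the first coordinates and set $k(\la, \sup_n i_n) = 0$. In the case of (1), also take a lower bound of the second coordinates.
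\end{proof}

\section{Plays are generic}

\begin{thm} \label{generic}
For any $\R$-name for a play of length $\xi$, $\R$ forces that $H_\xi$ is $V$-generic for $\p_\xi$.
\end{thm}

The idea of the proof is to turn the possible continuations of the play into promises. We then show that the play can follow any generic filter which obeys those promises.

Let $\chi$ be a large regular cardinal. Let $M \prec H(\chi)$ have size $\la$, be closed under $\ka$-sequences, include $\la$, and contain all of the objects fixed so far. Note that $\xi \subseteq M$. Fix a bijection $e : \la \to M$, and let $M_\gamma := e[\gamma]$.

Below, $G_\eta$ denotes an arbitrary $V$-generic filter on $\p_\eta$. It should not be confused with the name $H_\eta$. We write $T_\zeta$ and $U_\zeta$ for the trees as interpreted by $G_\zeta$, and $(c_\zeta,f_\zeta)$ for the generic approximation at coordinate $\zeta$. For $\beta \in c_\zeta$, let $n_\zeta(\beta)$ be the next member of $c_\zeta$, which has cofinality $\ka$.

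By recursion on $\zeta < \xi$ we define a $\p_\zeta$-name for a promise $\Gamma_\zeta = (C_\zeta, \mathcal F_\zeta, \Sigma_\zeta)$, together with the following notion.

\begin{definition}
In $V[G_\eta]$, a condition $x$ is \emph{alive below $\eta$} if $x \in M$, $x$ is ready below $\eta$, $r^x \res \eta \in G_\eta$, and for all $\zeta \in w^x \cap \eta$, $(c_\zeta,f_\zeta)$ obeys $\Gamma_\zeta$ above $\beta_\zeta(x)$ and $x \in M_{n_\zeta(\beta_\zeta(x))}$.
\end{definition}

Work in $V[G_\zeta]$. Suppose that $x \in M_\gamma$ is alive below $\zeta$ and fixes $(\zeta,i)$. Let $F(x,i,\gamma)$ be the set of matchings $s$ between $T_\zeta(\gamma)$ and $U_\zeta(\gamma)$ such that some $y \le_\zeta x$ which is alive below $\zeta$ forces that $\sigma_{\zeta,i} \res \gamma = s$. Let $\mathcal F_\zeta(\gamma)$ be the family of all of these sets.

Next, consider $\delta \in \la \cap \cof(\ka)$ and a limit ordinal $i \in S_\delta$. Suppose that $e(u_{\delta,i}(\iota)) = (x_\iota, d_\iota, t_\iota)$ for all $\iota < i$, where $\langle x_\iota : \iota < i \rangle$ is a descent, each $d_\iota$ is a small subset of $\xi$, and each $t_\iota < \ka$. Let $x^*$ be the limit of the descent, $d^* := \bigcup_\iota d_\iota$, and $t^* := \sup_\iota t_\iota$. If $\zeta \in d^*$, we attempt to define a condition $o_\zeta = o_\zeta(\delta,i)$, assuming that $o_{\zeta'}$ has been defined for all $\zeta' \in d^* \cap \zeta$. Let $m_\zeta$ be the limit of the descent consisting of $x^*$ followed by these $o_{\zeta'}$. If $m_\zeta$ fixes $(\zeta,t^*)$, let $o_\zeta$ be the $e$-least $y \le_\zeta m_\zeta$, if there is one, such that:
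\begin{itemize}
\item $y$ is alive below $\zeta$ and $\h_\zeta(y) \ge \delta$;
\item $y$ decides $\sigma_{\zeta,t^*} \res \delta$.
\end{itemize}
If $o_\zeta$ is defined and the decided value is a matching between $T_\zeta(\delta)$ and $U_\zeta(\delta)$, let $\Sigma_\zeta(\delta,i)$ be that value. In all other cases let $\Sigma_\zeta(\delta,i) := \emptyset$.

Finally, let $C_\zeta$ be a club of ordinals $\gamma > \ka$ of the form $Y \cap \la$, where $Y$ is an elementary substructure of a large enough $H(\chi')^{V[G_\zeta]}$ which contains $H(\chi)^V$, $e$, $\zeta$, $G_\zeta$, the earlier promises, and all of the other objects defined above. This completes the definition of $\Gamma_\zeta$.

We will refer to the following facts as \emph{elementarity}. Let $\gamma \in C_\zeta$. Any statement about these objects with parameters in $M_\gamma \cup \gamma$ which has a witness in $M$ has one in $M_\gamma$. Any subset of $M$ of size at most $\ka$ which is definable from such parameters is included in $M_\gamma$. If $\gamma$ has cofinality $\ka$, then $M_\gamma$ is closed under small sequences, and hence under limits of small descents.

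\begin{lemma} \label{alive}
\begin{enumerate}
\item Suppose that $\langle x_\nu \rangle$ is a small descent, $\langle \eta_\nu \rangle$ is non-decreasing, and $x_\nu$ is alive below $\eta_\nu$. Then the limit is alive below $\sup_\nu \eta_\nu$.
\item Suppose that $x \in M$ is ready below $\eta$, and $p \le r^x \res \eta$ is determined at each $\zeta \in w^x \cap \eta$ with the same working part as $r^x(\zeta)$. Then some extension of $p$ forces that $x$ is alive below $\eta$.
\item If $x$ is alive below $\eta$, then $n_\zeta(\beta_\zeta(x))$ is strictly increasing as a function of $\zeta \in w^x \cap \eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The descent is in $V$ by closure. Let $x$ be its limit and $\eta := \sup_\nu \eta_\nu$. Then $x$ is in $M$ and is ready below $\eta$, and $r^x \res \eta \in G_\eta$. Consider $\zeta \in w^x \cap \eta$, and let $\gamma := n_\zeta(\beta_\zeta(x))$. For all large $\nu$ we have that $\beta_\zeta(x_\nu) \le \beta_\zeta(x)$. So $\Gamma_\zeta$ is obeyed above $\beta_\zeta(x)$, and $x_\nu \in M_\gamma$ for all large $\nu$. Since $\gamma \in C_\zeta$ has cofinality $\ka$, $x \in M_\gamma$.

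(2) At each $\zeta \in w^x \cap \eta$, add to $p(\zeta)$ the pairs $(\beta_\zeta(x), \Gamma_\zeta)$ and $(\beta_\zeta(x),\Gamma)$, where $\Gamma$ is any promise whose club lies above $e^{-1}(x)$.

(3) Let $\zeta < \zeta'$ be in $w^x \cap \eta$ and $\gamma := n_{\zeta'}(\beta_{\zeta'}(x))$. Then $\gamma \in C_{\zeta'}$ and $x \in M_\gamma$. By elementarity, $w^x \cap \zeta' \subseteq M_\gamma$. Since $n_\zeta(\beta_\zeta(x))$ is definable from $x$, $\zeta$, and $G_{\zeta'}$, it is less than $\gamma$.
\end{proof}

We also need to consider conditions which have been advanced on an initial segment of the coordinates only. For $x$ ready below $\eta$, let $\ell^x_\eta := \sup(\{ \la^+ \} \cup \{ \ell_\zeta : \zeta \in w^x \cap \eta \})$.

\begin{definition}
Work in $V[G_\eta]$.
\begin{enumerate}
\item For $\zeta < \eta$ and $\beta \in c_\zeta$, a condition $y$ \emph{reaches $\beta$ at $(\zeta,i)$} if $y$ is alive below $\zeta$ and fixes $(\zeta,i)$, $(c_\zeta,f_\zeta)$ obeys $\Gamma_\zeta$ above $\beta$, $y \in M_{n_\zeta(\beta)}$, and $y$ forces that $\sigma_{\zeta,i}$ agrees with $f_\zeta$ at $\beta$.
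\item Suppose that $x$ is ready below $\eta$ and $r^x \res \eta \in G_\eta$. Let $\eta_0 := \sup(w^x \cap \eta)$. A condition $y$ is \emph{viable below $\eta$}, with witness $x$, if $y \le^{\ell^x_\eta} x$, $y$ is alive below $\eta_0$, and in the case that $\eta_0 \in w^x \cap \eta$, $y$ reaches some ordinal at $(\eta_0, i^x)$.
\end{enumerate}
\end{definition}

In (1), the restriction of $f_\zeta$ to level $\beta$ is in $V$, so the forced statement makes sense. If $x$ is alive below $\eta$ and $\zeta \in w^x \cap \eta$, then by (R2) and (P4), $x$ reaches $\beta_\zeta(x)$ at $(\zeta,i^x)$. In particular, $x$ is viable below $\eta$ with witness $x$.

\begin{proposition} \label{induction}
For all $\eta \le \xi$, the following hold in $V[G_\eta]$.
\begin{itemize}
\item[(I)$_\eta$] Suppose that $x$ is alive below $\eta$ and $\sup(w^x \cap \eta) = \eta > 0$. Then for all $\gamma < \la$ there is $y \le^{\ell^x_\eta} x$ which is alive below $\eta$ with $\h_\eta(y) \ge \gamma$.
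\item[(II)$_\eta$] Suppose that $y$ is viable below $\eta$ and $p \in G_\eta$. Then there is $z \le y$ in $\R$ which forces that $p \in H_\eta$. If $\eta < \xi$ and $y$ fixes $\eta$, then we can take $z \le_\eta y$.
\item[(III)$_\eta$] Suppose that $\eta < \xi$, and $y$ is viable below $\eta$ and fixes $\eta$. Let $p \in G_\eta \cap M$ and $\gamma < \la$. Let $E \in M$ be an open subset of $\R$ such that every $y' \le_\eta y$ has a $\le_\eta$-extension in $E$. Then there is $z \le_\eta y$ in $E$ which is alive below $\eta$ with $r^z \res \eta \le p$ and $\h_\eta(z) \ge \gamma$.
\end{itemize}
\end{proposition}

Theorem \ref{generic} follows from this proposition. To see this, let $D \subseteq \p_\xi$ be dense and let $x \in \R$. By Lemma \ref{ready}(1) we may assume that $x$ is ready below $\xi$, and we may choose $M$ to contain $x$. By Lemma \ref{alive}(2), some $p \in D$ forces that $x$ is alive below $\xi$. Applying (II)$_\xi$ to a generic filter containing $p$, we obtain $z \le x$ which forces that $p \in H_\xi$.

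We prove Proposition \ref{induction} by induction. Fix $\eta \le \xi$, assume that the proposition holds for all smaller ordinals, and work in $V[G_\eta]$. We do not assume that $\la$ is preserved when $\eta = \xi$. We begin with three lemmas about the coordinates less than $\eta$.

\begin{lemma} \label{split}
Suppose that $\zeta < \eta$, and $y$ is alive below $\zeta$ and fixes $(\zeta,i)$.
\begin{enumerate}
\item If $y$ forces that $a$ is a proper initial segment of a member of $\dom(\sigma_{\zeta,i})$, then $a \in T_\zeta$. The same holds for $\ran(\sigma_{\zeta,i})$ and $U_\zeta$.
\item Suppose that $y \in M_\gamma$, where $\gamma \in C_\zeta$ has cofinality $\ka$, and $Z \subseteq T_\zeta(\gamma) \cup U_\zeta(\gamma)$ is small. Then there is $z \le_\zeta y$ in $M_\gamma$ which is alive below $\zeta$ and forces that $\sigma_{\zeta,i}$ is separated at $\gamma$ and avoids $Z$.
\end{enumerate}
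\end{lemma}

\begin{proof}
(1) Since $\p_\zeta$ is $\la$-distributive and $\la^+$-c.c., some $p \in G_\zeta \cap M$ decides level $\dom(a)$ of both trees. By (III)$_\zeta$, some extension of $y$ forces that $p \in H_\zeta$. Now apply (P4).

(2) Work in $V[G_\zeta]$, and let $\mathcal A$ be the set of $z \le_\zeta y$ which are alive below $\zeta$. It is closed under limits of small descents. By (III)$_\zeta$ and elementarity, there is $z_0 \in \mathcal A \cap M_\gamma$ which decides an ordinal less than $\gamma$ at which $\sigma_{\zeta,i}$ is separated, and decides the size $\theta < \ka$ of $\dom(\sigma_{\zeta,i}) \cup \ran(\sigma_{\zeta,i})$. Choose in $M_\gamma$ a sequence of $\B_{\ell_\zeta}$-names $\langle \dot b_\nu : \nu < \theta \rangle$ which $z_0$ forces to enumerate this set.

Consider $\nu < \theta$ and $z \le z_0$ in $\mathcal A$. By (III)$_\zeta$, the extensions of $z$ in $\mathcal A$ decide arbitrarily long initial segments of $\dot b_\nu$, and by (1) these values are in $T_\zeta \cup U_\zeta$. Since both trees are Aronszajn, two of the values are incomparable. Repeat this $\ka$ many times, continuing each time from one of the two extensions and taking limits. We obtain $\ka$ many extensions of $z$ in $\mathcal A$ which decide pairwise incomparable initial segments of $\dot b_\nu$. If $z \in M_\gamma$, then by elementarity we may assume that these extensions are all in $M_\gamma$ and that the values have length less than $\gamma$. As $Z$ is small, one of the values is not below any member of $Z$.

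Now handle each $\nu < \theta$ in turn in this way, taking limits in $\mathcal A \cap M_\gamma$.
\end{proof}

The next lemma is the point at which the guessing system makes the different coordinates cooperate.

\begin{lemma} \label{cross}
Let $\delta < \la$ have cofinality $\ka$. Let $\langle x_\iota : \iota < \ka \rangle$ be a descent of members of $M_\delta$, $\langle d_\iota : \iota < \ka \rangle$ a $\subseteq$-increasing sequence of non-empty small subsets of $\eta$, and $\langle t_\iota : \iota < \ka \rangle$ either a constant sequence of ordinals less than $\ka$ or the sequence of times of the $x_\iota$. Assume that for all $\iota < \ka$ and $\zeta \in d_\iota$:
\begin{enumerate}
\item $\delta$ is a limit point of $c_\zeta$, and $(c_\zeta,f_\zeta)$ obeys $\Gamma_\zeta$ above some ordinal less than $\delta$;
\item $x_{\iota+1}$ forces that $\sigma_{\zeta,t_\iota}$ is separated at $\delta$, avoids the first $\iota$ nodes of $T_\zeta(\delta)$ and of $U_\zeta(\delta)$, and agrees with $f_\zeta$ at every member of $c_\zeta \cap \delta[\iota]$.
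\end{enumerate}
Then there is a limit ordinal $i \in S_\delta$ such that $e(u_{\delta,i}(\iota)) = (x_\iota,d_\iota,t_\iota)$ for all $\iota < i$, and for every $\zeta \in d^*$, if $o_\zeta(\delta,i)$ is defined then it reaches $\delta$ at $(\zeta,t^*)$.
\end{lemma}

\begin{proof}
Let $d := \bigcup_\iota d_\iota$. For every $\zeta \in d$ we have that $\delta \in C_\zeta$, and so $\zeta \in M_\delta$. By elementarity, the triples $(x_\iota,d_\iota,t_\iota)$ are in $M_\delta$, and the sets $A_\zeta \cap \delta$ for $\zeta \in d$ are distinct. Apply the guessing property to the function $\iota \mapsto e^{-1}(x_\iota,d_\iota,t_\iota)$ and to an enumeration of the pairs
$$
(\cd(A_\zeta \cap \delta), \ \cd(\Gamma_\zeta \res \delta)), \qquad \zeta \in d,
$$
padded with other pairs if $d$ is small. We obtain a limit ordinal $i \in S_\delta$ such that $u_{\delta,i}$ codes the first $i$ triples and, for all $\zeta \in d^* = \bigcup_{\iota < i} d_\iota$, $i$ is reserved for $\Gamma_\zeta$ at $\delta$. By taking a diagonal intersection, we may also assume that for all $\zeta \in d^*$, $i$ is in the club given by (O3) for $\Gamma_\zeta$ at $\delta$.

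Let $\zeta \in d^*$. The limit $x^*$ forces that $\sigma_{\zeta,t^*} = \bigcup_{\iota < i} \sigma_{\zeta,t_\iota}$. This is trivial if the supremum $t^*$ is attained. Otherwise $t^*$ is the time of $x^*$, so $x^*$ forces that $K(\la,t^*) = 0$ and (P4) applies. Hence $x^*$ forces that $\sigma_{\zeta,t^*}$ is separated at $\delta$, avoids the first $i$ nodes of $T_\zeta(\delta)$ and of $U_\zeta(\delta)$, and agrees with $f_\zeta$ at every member of $c_\zeta \cap \delta[i]$.

Suppose that $o_\zeta$ is defined. Since $o_\zeta \le x^*$, by Lemma \ref{split}(1) the value which it decides is a matching between $T_\zeta(\delta)$ and $U_\zeta(\delta)$. So this value is $\Sigma_\zeta(\delta,i)$, and it is a subset of $f_\zeta$ by (O3). Finally, $o_\zeta$ is definable from $\delta$ and $i$, so $o_\zeta \in M_{n_\zeta(\delta)}$ by elementarity.
\end{proof}

\begin{lemma} \label{reach}
Suppose that $\zeta < \eta$ and $y$ reaches $\beta$ at $(\zeta,t)$. Then for every $\gamma \ge \beta$ in $c_\zeta$, some $z \le_\zeta y$ reaches $\gamma$ at $(\zeta,t)$.
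\end{lemma}

\begin{proof}
We use induction on $\gamma$, for all $y$ and $\beta$ simultaneously. Assume that $\gamma > \beta$.

Suppose that $\gamma = n_\zeta(\gamma')$. Choose $y' \le_\zeta y$ which reaches $\gamma'$. Then $y' \in M_\gamma$, so $F := F(y',t,\gamma)$ is in $\mathcal F_\zeta(\gamma)$. All members of $F$ agree with $f_\zeta$ at $\gamma'$. By Lemma \ref{split} and (III)$_\zeta$, every small subset of $T_\zeta(\gamma) \cup U_\zeta(\gamma)$ is avoided by a member of $F$. So by (O2), some $s \in F$ is a subset of $f_\zeta$. By elementarity $F \subseteq M_{n_\zeta(\gamma)}$, and there is a witness $z \in M_{n_\zeta(\gamma)}$ to the fact that $s \in F$. Then $z$ reaches $\gamma$.

By Lemma \ref{alive}(1) and elementarity, the limit of a small descent of conditions which reach a non-decreasing sequence of ordinals reaches their supremum. This handles the case that $\gamma$ is a limit point of $c_\zeta$ of cofinality less than $\ka$.

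Suppose that $\gamma = \delta$ is a limit point of $c_\zeta$ of cofinality $\ka$. We build a descent $\langle x_\iota : \iota < \ka \rangle$ of $\le_\zeta$-extensions of $y$, each reaching an ordinal less than $\delta$. Let $x_0 := y$, and take limits at limit stages. Given $x_\iota$, extend it to reach some $\beta' \in c_\zeta$ with $\delta[\iota] \le \beta' < \delta$. Then apply Lemma \ref{split}(2) at $n_\zeta(\beta')$ to the restrictions of the first $\iota$ nodes of $T_\zeta(\delta)$ and of $U_\zeta(\delta)$. The result $x_{\iota+1}$ still reaches $\beta'$. Now apply Lemma \ref{cross} with $d_\iota = \{ \zeta \}$ and $t_\iota = t$. For the resulting $i$, $m_\zeta = x^*$ is alive below $\zeta$. So $o_\zeta(\delta,i)$ is defined by (III)$_\zeta$, and it reaches $\delta$.
\end{proof}

\begin{proof}[Proof of \textup{(I)}$_\eta$]
Let $\mathcal A$ be the set of $y \le^{\ell^x_\eta} x$ which are alive below $\eta$. It is closed under limits of small descents, and $w^y \cap \eta$ is cofinal in $\eta$ for all $y \in \mathcal A$.

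We first describe a way of extending a given $y \in \mathcal A$, which we call a \emph{sweep}. Let $d$ be a non-empty final segment of $w^y \cap \eta$. By recursion on $\zeta \in d$, let $m_\zeta$ be the limit of $y$ followed by $\langle y_{\zeta'} : \zeta' \in d \cap \zeta \rangle$, and choose $y_\zeta \le_\zeta m_\zeta$ which reaches some ordinal at $(\zeta,i^y)$. As long as these choices have been made for all $\zeta' \in d \cap \zeta$, $m_\zeta$ is viable below $\zeta$ with witness $y$, by Lemma \ref{alive}(1). So (III)$_\zeta$ applies to $m_\zeta$. If all of the choices can be made, then the limit of the $y_\zeta$ is in $\mathcal A$.

One way to make the choices is as follows. Let $\gamma_\zeta(y) := n_\zeta(\beta_\zeta(y))$, and choose any $y_\zeta \le_\zeta m_\zeta$ in $M_{\gamma_\zeta(y)}$ which is alive below $\zeta$. Such a condition reaches $\beta_\zeta(y)$ at $(\zeta,i^y)$, because $y$ does. By Lemma \ref{alive}(3) the earlier choices are in $M_{\gamma_\zeta(y)}$, and hence so is $m_\zeta$. Thus $y_\zeta$ exists by (III)$_\zeta$ and elementarity. If $\gamma < \gamma_\zeta(y)$, then we can require that $\h_\zeta(y_\zeta) \ge \gamma$. Alternatively, we can require that $y_\zeta$ satisfies the conclusion of Lemma \ref{split}(2). This proves:
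\begin{itemize}
\item[(a)] If $\gamma < \gamma_\zeta(y)$ for some $\zeta \in w^y \cap \eta$, then $y$ has an extension $z \in \mathcal A$ with $\h_\eta(z) \ge \gamma$.
\item[(b)] Given small sets $Z_\zeta \subseteq T_\zeta(\gamma_\zeta(y)) \cup U_\zeta(\gamma_\zeta(y))$ for $\zeta \in w^y \cap \eta$, $y$ has an extension in $\mathcal A$ which forces, for all such $\zeta$, that $\sigma_{\zeta,i^y}$ is separated at $\gamma_\zeta(y)$ and avoids $Z_\zeta$.
\end{itemize}

Suppose for a contradiction that (I)$_\eta$ fails. Let $\delta < \la$ be least such that some $x_0 \in \mathcal A$ has no extension $z \in \mathcal A$ with $\h_\eta(z) \ge \delta$, and fix such an $x_0$. Consider any $y \le x_0$ in $\mathcal A$. By (a), $\gamma_\zeta(y) \le \delta$ for all $\zeta \in w^y \cap \eta$. Since these ordinals are strictly increasing and there is no last one,
\begin{equation} \tag{$*$}
\beta_\zeta(y) < \gamma_\zeta(y) < \delta \quad \text{for all } \zeta \in w^y \cap \eta.
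\end{equation}
In particular, $y \in M_\delta$ and $\h_\eta(y) + 1 < \delta$. By the minimality of $\delta$, $y$ has extensions in $\mathcal A$ whose heights $\h_\eta$ exceed or equal any given ordinal less than $\delta$. So $\delta$ is a limit ordinal. As $\mathcal A$ is closed under limits of small descents, $\delta$ has cofinality $\ka$.

Build a descent $\langle x_\iota : \iota < \ka \rangle$ in $\mathcal A$, starting with $x_0$ and taking limits at limit stages. Let $d_\iota := w^{x_\iota} \cap \eta$ and $t_\iota := i^{x_\iota}$. Given $x_\iota$, first apply (b), where $Z_\zeta$ consists of the restrictions to $\gamma_\zeta(x_\iota)$ of the first $\iota$ nodes of $T_\zeta(\delta)$ and of $U_\zeta(\delta)$. Then extend further to $x_{\iota+1}$ with $\h_\eta(x_{\iota+1}) \ge \delta[\iota]$. By $(*)$, $\delta$ is a limit point of $c_\zeta$ for all $\zeta \in \bigcup_\iota d_\iota$. Also $x_{\iota+1}$ forces that $\sigma_{\zeta,t_\iota} \subseteq \sigma_{\zeta,t_{\iota+1}}$, and that the latter agrees with $f_\zeta$ at $\beta_\zeta(x_{\iota+1}) \ge \delta[\iota]$. So the hypotheses of Lemma \ref{cross} hold. Fix $i$ as in its conclusion. Then $x^* = x_i$, $d^* = w^{x^*} \cap \eta$, and $t^* = i^{x^*}$.

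We claim that the conditions $o_\zeta(\delta,i)$ for $\zeta \in d^*$ are defined and form a sweep of $x^*$. Assume that this is so for the members of $d^* \cap \zeta$. Then $m_\zeta$ is viable below $\zeta$ and fixes $(\zeta,t^*)$, so $o_\zeta$ is defined by (III)$_\zeta$. By Lemma \ref{cross} it reaches $\delta$ at $(\zeta,t^*)$, which proves the claim. The limit $z \in \mathcal A$ of this sweep extends $x_0$. Since $\h_\zeta(o_\zeta) \ge \delta$ for all $\zeta \in d^*$, $\h_\eta(z) \ge \delta$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of \textup{(II)}$_\eta$]
Let $x$ witness that $y$ is viable, and let $\eta_0 := \sup(w^x \cap \eta)$ and $\ell := \ell^x_\eta$. We build a descending sequence $\langle p_n : n < \omega \rangle$ in $G_\eta$ below $p$ and $r^x \res \eta$, and a descent $\langle y_n : n < \omega \rangle$ of conditions which are viable with witness $x$. Let $y_0 := y$.

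Given $y_n$, use Lemma \ref{determined}(1) to choose $p_n \le r^{y_n} \res \eta_0$ which is determined at each member of $(w^{y_n} \cap \eta_0) \cup (w^x \cap \eta)$. Let $\gamma_n < \la$ be a bound on its heights at these coordinates. Now choose $y_{n+1} \le^\ell y_n$ such that $\h_{\eta_0}(y_{n+1}) \ge \gamma_n$ and, if $\eta_0 \in w^x \cap \eta$, such that $y_{n+1}$ reaches an ordinal greater than $\gamma_n$ at $(\eta_0,i^x)$. In the case that $\eta_0 \in w^x \cap \eta$, we obtain $y_{n+1}$ from Lemma \ref{reach}, followed by (III)$_{\eta_0}$ and elementarity. Otherwise we use (I)$_{\eta_0}$, or do nothing if $\eta_0 = 0$.

Let $p^* \in G_\eta$ be the greatest lower bound of the $p_n$, and let $y^*$ be the limit of the $y_n$. Then $p^*$ extends $r^x \res \eta$ and $r^{y^*} \res \eta_0$. At each $\zeta \in w^{y^*} \cap \eta_0$, $p^*$ is determined and has height at most $\beta_\zeta(y^*)$, so it has the same working part as $r^{y^*}(\zeta)$. If $\eta_0 \in w^x \cap \eta$, then $p^*$ is determined at $\eta_0$, and $y^*$ forces that $\sigma_{\eta_0,i^x}$ agrees with the working part of $p^*(\eta_0)$ at its top level.

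Let $t(\zeta) := i^{y^*}$ for $\zeta < \eta_0$, and $t(\zeta) := i^x$ for $\eta_0 \le \zeta < \eta$. The condition $y^*$ decides the pairs $(\ell(\zeta,t(\zeta)), t(\zeta))$ for $\zeta < \eta$, and they form a small set. None of them is in the domain of the first coordinate of $y^*$. For $\zeta < \eta_0$ this holds by (R3) for $y^*$. For $\zeta \ge \eta_0$ the pair is $(\ell,i^x)$, and we use (R3) for $x$ and the fact that $y^* \le^\ell x$. Extend $y^*$ to $z$ by making $p^*$ the proposal at all of these pairs. If $y$ fixes $\eta$, then all of the locations which we have used are less than $\ell_\eta$, so $z \le_\eta y$.

Let $i := i^{y^*} + 1$, and work in an extension by a generic filter on $\R$ which contains $z$. We show by induction on $\zeta \le \eta$ that $r_i \res \zeta \le p^* \res \zeta$. Limit steps are immediate. Assume that this holds for $\zeta < \eta$, so that $p^* \res \zeta \in H_\zeta$. If $\zeta \notin w_{t(\zeta)}$, then $\sigma_{\zeta,t(\zeta)}$ is empty. Otherwise it agrees with $p^*(\zeta)^{H_\zeta}$, by (P4) and the properties of $p^*$ listed above. So the proposal at time $t(\zeta)$ is not rejected at $\zeta$. Since $p^* \res \zeta$ forces that $p^*(\zeta) \le r_{t(\zeta)}(\zeta)$, it forces that $r_{t(\zeta)+1}(\zeta) = p^*(\zeta)$. As $t(\zeta) < i$, this completes the induction. So $z$ forces that $p \in H_\eta$.
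\end{proof}

\begin{proof}[Proof of \textup{(III)}$_\eta$]
Work in $V$. Let $p' \le p$ force that $y$ is viable below $\eta$. It suffices to find an extension of $p'$ which forces the conclusion. By (II)$_\eta$, applied to a generic filter containing $p'$, some $\le_\eta$-extension of $y$ forces that $p' \in H_\eta$. By the choice of $E$ and Lemma \ref{ready}(2), there is $z' \le_\eta y$ in $E$ which is ready below $\eta$ such that $r^{z'} \res \eta$ is a determined extension of $p'$ and $\h_\eta(z') \ge \gamma$.

The sequence of working parts of $r^{z'} \res \eta$ is in $M$, since $M$ is closed under $\ka$-sequences. As $M \prec H(\chi)$, there is $z \le_\eta y$ in $E \cap M$ which is ready below $\eta$ such that $\h_\eta(z) \ge \gamma$ and $r^z \res \eta$ is a determined extension of $p$ with those same working parts. By Lemma \ref{determined}(2), $r^z \res \eta$ and $r^{z'} \res \eta$ have a common extension with the same working parts. By Lemma \ref{alive}(2), a further extension forces that $z$ is alive below $\eta$.
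\end{proof}

This completes the proofs of Proposition \ref{induction} and Theorem \ref{generic}.

\section{Club isomorphisms together with GCH}

We can now prove the main theorem. In this section $\la$ is a large cardinal, which is collapsed to become $\kp$.

\begin{thm} \label{main}
Assume \GCH. Let $\ka$ be a regular uncountable cardinal and let $\la > \ka$ be totally indescribable. Then there is a $\ka$-closed forcing which preserves all cardinals outside of the interval $(\ka,\la)$ and forces:
\begin{enumerate}
\item $\la = \kp$ and \GCH\ holds;
\item any two normal $\ka$-complete $\kp$-Aronszajn trees are club isomorphic.
\end{enumerate}
\end{thm}

A totally indescribable cardinal remains so in $L$, so the assumption of \GCH\ costs nothing in consistency strength.

Let $g$ be the generic function added by $\col(\ka,<\!\la)$. Then $V[g]$ satisfies \GCH\ and $\la = \kp$. For $\delta \in \la \cap \cof(\ka)$ in $V[g]$, let
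$$
S_\delta := \{ i < \ka : g(\delta,i) \ne 0 \}.
$$
Letting the non-zero values of $g(\delta,\cdot)$ code bounded subsets of $\ka$, the usual density argument shows that $\Diamond(S_\delta)$ holds. Fix a guessing system in $V[g]$ with these sets $S_\delta$. All admissible iterations in $V[g]$ will be relative to this system. The main theorem is a consequence of the following iteration theorem.

\begin{thm} \label{distributive}
In $V[g]$, every admissible iteration of length less than $\la^+$ is $\la$-distributive.
\end{thm}

Let us derive Theorem \ref{main}. By Theorem \ref{distributive}, we can recursively define in $V[g]$ an admissible iteration of length $\la^+$. We use standard bookkeeping to list, cofinally often, all pairs of nice names for subsets of ${}^{<\la}\ka$. In the event that a listed pair is not a pair of standard trees, we use a special standard tree in place of both. Every condition in $\p_{\la^+}$ belongs to an earlier stage, so by Lemma \ref{determined}, $\p_{\la^+}$ is $\la^+$-c.c. Hence every $\la$-sequence of ordinals in the final model appears at an earlier stage. In particular, $\p_{\la^+}$ is $\la$-distributive, so $\la$ is preserved and $2^\ka = \la$. Since $\p_{\la^+}$ has size $\la^+$, \GCH\ holds at $\la$ and above as well. Any two standard trees in the final model appear at some stage, are standard there, and are made club isomorphic at a later stage.

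It remains to prove Theorem \ref{distributive}. We use indescribability in the following form, which is a local version of the embedding characterization of shrewd cardinals in \cite{Lu}.

\begin{lemma} \label{reflect}
In $V$, for every $a \in H(\la^{+3})$ there are an inaccessible cardinal $\delta$ with $\ka < \delta < \la$, a set $X \prec H(\delta^{+3})$ of size $\delta$ with $\delta + 1 \subseteq X$, and an elementary embedding $j : X \to H(\la^{+3})$, such that $j \res \delta$ is the identity, $j(\delta) = \la$, and $a \in \ran(j)$.
\end{lemma}

\begin{proof}
Choose $b : \la \to H(\la^{+3})$ whose range is an elementary substructure, such that $b(1) = \la$, $b(3) = a$, and $b(2 \cdot \alpha) = \alpha$ for all $\alpha < \la$. Let $\Delta \subseteq V_\la$ be the set of all $(\varphi,\alpha_0,\ldots,\alpha_n)$ such that $H(\la^{+3}) \models \varphi(b(\alpha_0),\ldots,b(\alpha_n))$. Consider the statement that $\la$ is an inaccessible cardinal greater than $\ka$, and that $\Delta$ arises in this way from some $b$ with elementary range, $b(1) = \la$, and $b(2 \cdot \alpha) = \alpha$. Members of $H(\la^{+3})$ are coded by members of $V_{\la+3}$, so this is a statement of finite order about $(V_\la,\in,\Delta,\ka)$. It therefore holds of some $\delta < \la$ and $\Delta \cap V_\delta$, with a witness $\bar b$. Let $X := \ran(\bar b)$ and $j(\bar b(\alpha)) := b(\alpha)$.
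\end{proof}

\begin{proposition} \label{master}
In $V[g]$, let $\p_\xi$ be an admissible iteration with $\xi < \la^+$, and let $p \in \p_\xi$ and $a \in H(\la^{+3})$. Then there are $N \prec H(\la^{+3})$ of size $\ka$, which includes $\ka + 1$ and contains $a$, $p$, and the iteration, and $q \le p$ such that:
\begin{enumerate}
\item for all $\eta \in N \cap (\xi+1)$, if $\p_\eta$ is $\la^+$-c.c.\ then $q \res \eta$ is $(N,\p_\eta)$-generic;
\item for all $\zeta \in N \cap \xi$, $q \res \zeta$ forces that for every dense $D \subseteq \dot \q_\zeta$ in $N[\dot G_\zeta]$, $q(\zeta)$ extends a member of $D \cap N[\dot G_\zeta]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose names for $a$, $p$, the iteration, and the guessing system, and a condition in the generic filter which forces our assumptions about them. Apply Lemma \ref{reflect} to obtain $j : X \to H(\la^{+3})$ with these objects and $\xi$ in its range. Let $W := V[g \res \delta]$, and let $K$ be the rest of $g$, which is $W$-generic for $\B := \col(\ka,[\delta,\la))$. The model $X' := X[g \res \delta]$ is an elementary substructure of $H(\delta^{+3})^W$, and $j$ lifts to an embedding of $X'$ into $H(\la^{+3})^{V[g]}$. Let $N$ be its range. Note that $H(\delta)^W \subseteq X'$ and $j$ is the identity on $H(\delta)^W$.

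We use bars for preimages under $j$. In $W$, \GCH\ holds and $\delta = \kp$. By elementarity, $\bar \p_{\bar \xi}$ is an admissible iteration in $W$, relative to the restriction of our guessing system. So Sections 2 and 3 apply in $W$, with $\delta$ in the role of $\la$ and $\la$ in the role of $\Lambda$. Fix an enumeration of $\bar \p_{\bar \xi}$ in $W$, and use its restrictions for the shorter iterations. In $V[g]$, fix an injection $\zeta \mapsto a_\zeta$ of $\bar \xi$ into $\ka$. Note that $\bar \xi \subseteq X'$.

By recursion on $\zeta < \bar \xi$ we define the coordinate $q(j(\zeta))$, and a $\p_{j(\zeta)}$-name for move $\zeta$ of a play over $W$ with $r_0 = \bar p$. All other coordinates of $q$ are trivial. We maintain the following for $\eta \le \bar \xi$.
\begin{itemize}
\item[(i)] $q \res j(\eta)$ forces that the first $\eta$ moves form a play, and that $H_\eta$ is $W$-generic for $\bar \p_\eta$.
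\item[(ii)] If $\bar r \in X'$ and $q' \le q \res j(\eta)$ forces that $\bar r \in H_\eta$, then $q' \le j(\bar r)$.
\end{itemize}
The recursion can be carried out in $W[K]$ for every $\B$-generic $K$, so it produces $\B$-names in $W$. Thus the second half of (i) follows from the first by Theorem \ref{generic}, where $\dot{\mathbb D}$ names the part of $\p_{j(\eta)}$ below $q \res j(\eta)$. The first half of (i) is automatic at limit stages.

Suppose that (i) and (ii) hold for $\zeta$. Work in $V[g][G]$, where $G$ is generic for $\p_{j(\zeta)}$ and contains $q \res j(\zeta)$. By (ii), $j[H_\zeta \cap X'] \subseteq G$. Since $\bar \p_\zeta$ is $\delta^+$-c.c., its maximal antichains which belong to $X'$ are subsets of $X'$. So $j$ lifts to an elementary embedding of $X'[H_\zeta]$ onto $N[G]$.

Let $T$ and $U$ be the trees at coordinate $j(\zeta)$. Their preimages are $T \res \delta$ and $U \res \delta$, so the nodes of $T(\delta)$ and $U(\delta)$ are cofinal branches of the trees at coordinate $\zeta$ of the play. Every node of height less than $\delta$ has $\ka$ many extensions on level $\delta$, by elementarity and normality. Let $\langle \Gamma^\nu : \nu < \ka \rangle$ enumerate, without repetition, the promises for $T$ and $U$ in $N[G]$, and write $\Sigma^\nu$ for the last component of $\Gamma^\nu$. The preimage of $\Gamma^\nu$ is $\Gamma^\nu \res \delta$, so these restrictions are distinct.

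We define $\tau_\zeta$ by describing how the matchings $\sigma_{\zeta,i}$ between $T(\delta)$ and $U(\delta)$ are obtained from the conditions $q_{\zeta,i'}$ for $i' \le i$. Let $\sigma^-_i := \bigcup_{i' < i} \sigma_{\zeta,i'}$. In the play, this matching agrees with $q_{\zeta,i}$, by the rule for rejecting proposals and by continuity. (The value of $\tau_\zeta$ on sequences for which this fails is irrelevant.) If $i \le a_\zeta$ or $i \notin S_\delta$, let $\sigma_{\zeta,i} := \sigma^-_i$. Otherwise we enlarge $\sigma^-_i$ in two steps.
\begin{itemize}
\item Let $\nu$ be least, if there is any, such that $i$ is reserved for $\Gamma^\nu$ at $\delta$. If $\sigma^-_i \cup \Sigma^\nu(\delta,i)$ is a matching which agrees with $q_{\zeta,i}$, add $\Sigma^\nu(\delta,i)$.
\item Extend the result to a matching which agrees with $q_{\zeta,i}$, whose domain and range contain the first $i$ nodes of $T(\delta)$ and of $U(\delta)$ respectively.
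\end{itemize}
Then (P4) holds, because $i \notin S_\delta$ whenever $K(\delta,i) = 0$.

The earlier moves, together with $a_\zeta$ and $\tau_\zeta$, form a member of $H(\la)$. Since $\p_{j(\zeta)}$ is $\la$-distributive, this set is in $V[g]$, and so by the $\la$-c.c.\ of the collapse it is in $W[K \res \ell]$ for some $\ell < \la$. Let $\ell_\zeta$ be the least such $\ell$ which satisfies (P1). Then (P2) holds.

We now have a play of length $\zeta + 1$, so $H_{\zeta+1}$ is $W$-generic by Theorem \ref{generic}. Hence the conditions $q_{\zeta,i}$ generate a $W[H_\zeta]$-generic filter $I$ on $\bar \q_\zeta$. Let $(c,f)$ be its generic approximation, so that $c$ is a club in $\delta$. Let $\sigma := \bigcup_i \sigma_{\zeta,i}$. This is a bijection of $T(\delta)$ onto $U(\delta)$, and it agrees with $f$ at every member of $c$. Define
$$
q(j(\zeta)) := (c \cup \{ \delta \}, \ f \cup \sigma, \ \Psi),
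$$
where $\Psi$ is the set of all $(\beta, j(\bar \Gamma))$ such that $(\beta, \bar \Gamma)$ appears in a member of $I \cap X'[H_\zeta]$.

Let us check that this is a condition. Let $(\beta,\Gamma^\nu) \in \Psi$. Every proper initial segment of $(c,f)$ is fixed by $j$ and obeys the preimage of $\Gamma^\nu$ above $\beta$, and hence it obeys $\Gamma^\nu$ above $\beta$. It follows that $\delta$ is in the club of $\Gamma^\nu$. It remains to verify (O3) at $\delta$. For club many $i < \ka$ the following hold:
\begin{itemize}
\item $i > a_\zeta$, and the height of $q_{\zeta,i}$ is $\delta[i]$, which is a limit point of $c$;
\item the domain and range of $\sigma^-_i$ consist exactly of the first $i$ nodes of $T(\delta)$ and of $U(\delta)$;
\item if $i$ is reserved for $\Gamma^\nu$ at $\delta$, then it is not reserved for $\Gamma^{\nu'}$ for any $\nu' < \nu$.
\end{itemize}
If such an $i$ satisfies the hypothesis of (O3), then $\sigma^-_i \cup \Sigma^\nu(\delta,i)$ is a matching which agrees with $q_{\zeta,i}$. So $\Sigma^\nu(\delta,i) \subseteq \sigma$, as required.

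The condition $q(j(\zeta))$ extends the image under $j$ of every member of $I \cap X'[H_\zeta]$. Since $\bar \q_\zeta$ is $\delta^+$-c.c., $I$ meets every dense set in $X'[H_\zeta]$ inside that model. This gives (2).

To verify (ii) for any $\eta$, suppose that $q' \le q \res j(\eta)$ forces that $\bar r \in H_\eta$. For each $\zeta < \eta$, $H_{\zeta+1}$ is defined in the extension by $\p_{j(\zeta)}$. So $q' \res j(\zeta)$ forces that $\bar r \res (\zeta+1) \in H_{\zeta+1}$, and hence that $q(j(\zeta)) \le j(\bar r)(j(\zeta))$. The support of $j(\bar r)$ is the pointwise image of the support of $\bar r$. It follows that $q' \le j(\bar r)$.

This completes the recursion. Since $r_0 = \bar p$, (ii) implies that $q \le p$. Finally, if $\p_{j(\eta)}$ is $\la^+$-c.c., then $\bar \p_\eta$ is $\delta^+$-c.c.\ in $W$, so $H_\eta$ meets every dense set in $X'$ inside $X'$. Together with (ii), this gives (1).
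\end{proof}

\begin{proof}[Proof of Theorem \ref{distributive}]
Work in $V[g]$. Let $\p_\xi$ be an admissible iteration with $\xi < \la^+$, let $p \in \p_\xi$, and let $\vec D$ be a $\ka$-sequence of dense open subsets of $\p_\xi$. Apply Proposition \ref{master} $\omega$ many times to obtain pairs $(N_m,q_m)$ such that $\vec D \in N_0$, $q_0 \le p$, $N_m$ and $q_m$ are in $N_{m+1}$, and $q_{m+1} \le q_m$. Let $N := \bigcup_m N_m$, and let $q$ be the greatest lower bound of the $q_m$. The support of $q$, and of any condition in $N$, is a subset of $N$.

We claim that for all $\eta \in N \cap (\xi + 1)$ and $r \in N \cap \p_\eta$, if $q \res \eta$ is compatible with $r$, then $q \res \eta \le r$. Note that if the claim holds for $\eta$ and $\p_\eta$ is $\la^+$-c.c., then by Proposition \ref{master}(1), $q \res \eta$ belongs to every dense open subset of $\p_\eta$ which is in $N$.

We prove the claim by induction on $\eta$. Suppose that $q \res \eta$ is compatible with $r$, and let $\zeta$ be in the support of $r$. Choose $m$ such that $r$ and $\zeta$ are in $N_m$. By Proposition \ref{master}(2), $q \res \zeta$ forces that $q_m(\zeta)$ either extends $r(\zeta)$ or is incompatible with it. The conditions which decide whether $q_m(\zeta) \le r(\zeta)$ form a dense open subset of $\p_\zeta$ in $N$. Since $\p_\zeta$ is $\la^+$-c.c., the inductive hypothesis implies that $q \res \zeta$ is in this set. As $q \res \eta$ and $r$ are compatible, $q \res \zeta$ forces that $q(\zeta) \le q_m(\zeta) \le r(\zeta)$. This proves the claim.

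It follows that for all $\zeta \in N \cap \xi$, $q \res \zeta$ decides the working part of every $q_m(\zeta)$. So $q$ is determined. Since $p$ was arbitrary, $\p_\xi$ is $\la^+$-c.c.\ by Lemma \ref{determined}(3). We can therefore apply the remark following the claim to $\eta = \xi$, and conclude that $q$ belongs to every set in the sequence $\vec D$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{corollary}
In the model of Theorem \ref{main}, every $\kp$-Aronszajn tree is special. In particular, \GCH\ holds and there are no $\kp$-Suslin trees.
\end{corollary}

\begin{proof}
We adapt the argument of \cite[Proposition 3.7]{K1}. Let $S$ be a $\kp$-Aronszajn tree, and index each of its levels by non-zero ordinals less than $\ka$. Map each node to the sequence of indices of the nodes less than or equal to it. This map is strictly increasing. Close its range under initial segments and under unions of small chains to obtain an Aronszajn tree $S'$. Let $R$ be a special standard tree, and let
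$$
T := S' \cup \{ a^\frown \langle 0 \rangle^\frown b : a \in S', \ b \in R \}.
$$
Then $T$ is standard, so it is club isomorphic to $R$. Thus $T \res C$ is special for some club $C$ containing $0$. Color a node $a \in T$ by the color of $a \res \beta$, where $\beta$ is the largest member of $C$ not above $\dom(a)$, together with the index of $\dom(a)$ in a $\ka$-enumeration of the interval from $\beta$ to the next member of $C$. This shows that $T$ is special, and hence so is $S$.
\end{proof}

We close with two remarks. First, $\Diamond(\kp)$ holds in our model by a theorem of Shelah \cite{Sh}. So $\Diamond(\kp)$ cannot take the place of the principles concentrating on cofinality $\ka$ which are used in \cite{CK} and \cite{K2}. Secondly, some large cardinal is necessary for Theorem \ref{main}. Under \GCH, $\square(\kp)$ implies that there is a $\kp$-Suslin tree \cite{Ri}, and the failure of $\square(\kp)$ implies that $\kp$ is weakly compact in $L$ \cite{To}. We have not determined the exact consistency strength.

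\begin{thebibliography}{99}

\bibitem{AS} U.~Abraham and S.~Shelah. Isomorphism types of Aronszajn trees. \emph{Israel J. Math.}, 50:75--113, 1985.

\bibitem{AG} D.~Asper\'o and M.~Golshani. The special Aronszajn tree property at $\aleph_2$ and GCH. Preprint, arXiv:1809.07638.

\bibitem{BR} A.~M. Brodsky and A.~Rinot. A microscopic approach to Souslin-tree constructions, Part I. \emph{Ann. Pure Appl. Logic}, 168:1949--2007, 2017.

\bibitem{CK} J.~Chavez and J.~Krueger. Some results on non-club isomorphic Aronszajn trees. \emph{Notre Dame J. Form. Log.}, 63, 2022.

\bibitem{Ka} A.~Kanamori. Perfect-set forcing for uncountable cardinals. \emph{Ann. Math. Logic}, 19:97--114, 1980.

\bibitem{K1} J.~Krueger. Club isomorphisms on higher Aronszajn trees. \emph{Ann. Pure Appl. Logic}, 169:1044--1081, 2018.

\bibitem{K2} J.~Krueger. A large pairwise far family of Aronszajn trees. arXiv:2101.01814.

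\bibitem{LS} R.~Laver and S.~Shelah. The $\aleph_2$-Souslin hypothesis. \emph{Trans. Amer. Math. Soc.}, 264:411--417, 1981.

\bibitem{Lu} P.~L\"ucke. Structural reflection, shrewd cardinals and the size of the continuum. \emph{J. Math. Log.}, 22, 2022.

\bibitem{Ri} A.~Rinot. Higher Souslin trees and the GCH, revisited. \emph{Adv. Math.}, 311:510--531, 2017.

\bibitem{PIF} S.~Shelah. \emph{Proper and Improper Forcing}. Springer, second edition, 1998.

\bibitem{Sh} S.~Shelah. Diamonds. \emph{Proc. Amer. Math. Soc.}, 138:2151--2161, 2010.

\bibitem{SK} C.~I. Steinhorn and J.~H. King. The uniformization property for $\aleph_2$. \emph{Israel J. Math.}, 36:248--256, 1980.

\bibitem{To} S.~Todor\v{c}evi\'c. Partitioning pairs of countable ordinals. \emph{Acta Math.}, 159:261--294, 1987.

\end{thebibliography}

\end{document}
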